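# Singularities and frontogenesis for the semigeostrophic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the unforced semigeostrophic equations in a bounded convex domain can develop fronts, that is, jump discontinuities inside the fluid, in finite time. In every smooth convex planar domain this happens before any prescribed time for a set of smooth data that is open in $C^1$ and dense in $W^{2,r}$ for all $r<\infty$. It also happens with uniform potential vorticity. In three dimensions we obtain temperature fronts above flat ground, from data close to a stably stratified state of rest. The conclusions hold for every weak solution with the given datum. The proofs adapt the Lagrangian description of boundary layer separation: particles follow a regular area preserving flow in an auxiliary space, and the singularity appears when their physical position is recovered from conservation of volume.

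## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be bounded, open and convex. We study the incompressible semigeostrophic equations

$$
\begin{cases}
\partial_t\nabla P+(u\cdot\nabla)\nabla P=J(\nabla P-x),\\
\operatorname{div}u=0,\qquad u\cdot n|_{\partial\Omega}=0,\\
P_t=P(t,\cdot)\ \text{is convex}.
\end{cases}\tag{1.1}
$$

Here $Jv=(-v_2,v_1)$ if $d=2$, and $Jv=(-v_2,v_1,0)$ if $d=3$. The vector $J(\nabla P-x)$ is the geostrophic wind, $\det D^2P$ is the potential vorticity, and for $d=3$ the derivative $\partial_3P$ is the temperature. Convexity expresses static and inertial stability. The pair $P=|x|^2/2$, $u=0$ is a state of rest.

### 1.1. Historical background

#### 1.1.1. Atmospheric fronts

System (1.1) models rotating flows at large scales [13]. Much of its interest comes from *frontogenesis*, the formation of discontinuities of wind and temperature out of smooth fields. Hoskins and Bretherton [14] found solutions of vertical slice models whose gradients become infinite at the ground in finite time. Those flows occupy a horizontally unbounded region and are driven by an imposed strain or shear of infinite energy. Cullen and Purser [9] proposed a continuation past the singularity by a geometric construction, in which a front extends from the boundary into the fluid.

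#### 1.1.2. Existence and regularity of solutions

The mathematical theory uses the variable $X=\nabla P$. The measure $\rho_t=(\nabla P_t)_\#dx$ solves

$$
\partial_t\rho+\operatorname{div}\big(\rho\,J(X-\nabla P_t^*(X))\big)=0,\tag{1.2}
$$

where $P_t^*$ is the Legendre transform. Conversely, $\nabla P_t$ is the optimal transport map from $dx$ to $\rho_t$. Benamou and Brenier [3] constructed global weak solutions of (1.2), in particular for bounded and compactly supported $\rho_0$. Cullen and Feldman [8] obtained Lagrangian solutions in physical space. Eulerian weak solutions are due to Ambrosio, Colombo, De Philippis and Figalli [1], on $\mathbb T^2$ and, for suitable $\rho_0$ of full support, in convex domains.

Smooth solutions exist for a short time. This was proved by Loeper [15] in the periodic case and by Silini [16] in smooth bounded planar domains. Weak–strong uniqueness was proved by Feldman and Tudorascu [11].

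#### 1.1.3. Loss of regularity

Without a boundary, Caffarelli's theory [5] keeps $\nabla P$ Hölder continuous when the potential vorticity lies between two positive constants; see [15]. In a bounded domain that theory requires the support of $\rho_t$ to be convex, and [5] gives discontinuous optimal maps onto nonconvex sets. Nonconvexity alone does not force a discontinuity, however.

To our knowledge, it has remained open whether the unforced evolution (1.1) in a bounded domain creates a front from smooth data, and even whether its classical solutions can break down. We answer both questions affirmatively, for $d=2$ and $d=3$.

### 1.2. Results

#### 1.2.1. Weak solutions and fronts

A *classical solution* on $[0,T]$ has $\nabla P\in C^1$, $D^2P>0$, and $u,\nabla u$ continuous on $[0,T]\times\overline\Omega$, with the flow of $u$ preserving $\overline\Omega$. Our smooth data belong to

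$$
\mathcal S=\{P_0\in C^\infty(\overline\Omega):\ D^2P_0>0\text{ on }\overline\Omega\}.
$$

We use no uniqueness statement for weak solutions, and so adopt a wide definition.

**Definition 1.1.** A family $(P_t)_{0\le t\le T}$ of convex Lipschitz functions on $\Omega$ is a *weak solution* if there are a measure space of labels $(\mathcal A,da)$ and measurable maps $x,X:[0,T]\times\mathcal A\to\mathbb R^d$ such that:

* for every $t$, the map $x(t,\cdot)$ sends $da$ to Lebesgue measure on $\Omega$, and $X(t,a)=\nabla P_t(x(t,a))$ for almost every $a$;
* for almost every $a$, the curve $X(\cdot,a)$ is absolutely continuous and $\dot X=J(X-x)$.

Classical solutions are weak solutions. So are the solutions of [3]: the superposition principle [2, Theorem 8.2.1] represents $\rho$ by a measure on integral curves $X$ of the vector field in (1.2), and one sets $x=\nabla P_t^*(X)$.

**Definition 1.2.** A weak solution has a *front* at time $t$ if the set of points of the open set $\Omega$ where $P_t$ is not differentiable has positive $\mathcal H^{d-1}$ measure.

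Up to an $\mathcal H^{d-1}$-null set, this is the jump set of the $BV$ map $\nabla P_t$.

#### 1.2.2. Generic frontogenesis in two dimensions

Here $\Omega\subset\mathbb R^2$ is smooth, $\tau$ is the counterclockwise unit tangent to $\partial\Omega$, and $\kappa\ge0$ is the curvature.

**Theorem 1 (Fronts at a wall).** *Let $(\bar P,\bar u)$ be a classical solution on $[0,T]$. Let $x_0\in\partial\Omega$ satisfy $\kappa\,\bar u\cdot\tau\ne1$ at $(0,x_0)$. There is $t_*\in(0,T]$, with $t_*=T$ for the state of rest, such that for each $t_1\in(0,t_*)$ there are $\delta,h_0,c>0$ with the following property.*

*Let $0<h\le h_0$, let $P_0\in C^1(\overline\Omega)$ be convex, and assume that $q=P_0-\bar P_0$ satisfies*

$$
\|\nabla q\|_{L^2}<\delta h^2,\qquad \|\nabla q\|_{L^\infty}>h,\qquad |\nabla q|<\frac h4\ \text{ on }\ \overline\Omega\setminus\mathcal B(x_0,\delta h).\tag{1.3}
$$

*Then every weak solution with datum $P_0$ has a front at every time $t\in[t_1,t_*]$. More precisely,*

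$$
\mathcal H^1\{x\in\Omega:\ \operatorname{diam}\partial P_t(x)\ge ch\}>0.
$$

**Corollary 1.3.** *Let $\Omega\subset\mathbb R^2$ be smooth, bounded and convex, and let $T>0$.*

*(i) There is a subset of $\mathcal S$, open for the $C^1$ topology and dense for the $W^{2,r}$ topology for every $r<\infty$, from which every weak solution has a front throughout some subinterval of $(0,T)$.*

*(ii) For each $t_1\in(0,T)$ there are $P_0\in\mathcal S$ with $\det D^2P_0\equiv1$, arbitrarily close to $|x|^2/2$ in $C^1$, from which every weak solution has a front at all times in $[t_1,T]$.*

#### 1.2.3. Temperature fronts above flat ground

Let $\Omega=D\times(0,1)$, where $D\subset\mathbb R^2$ is bounded, open, convex and contains $0$. Write $x=(x_H,x_3)$. Let $\bar p\in C_c^\infty(D)$ be radial and nonzero, with $|D^2\bar p|\le1/2$. Then

$$
\bar P=\tfrac12|x|^2+\bar p(x_H)\tag{1.4}
$$

is a steady vortex in a uniformly stratified fluid.

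Fix a smooth convex function $G$ on $\mathbb R$ with $G=0$ on $[0,\infty)$, $G'<0$ on $(-\infty,0)$, and $G'(-1)=-1$. We add to (1.4) a shallow cold anomaly centred at a point $y_0\in D$:

$$
q(x)=\frac{h^2}{8}\,G\Big(\frac{x_3}{\delta h}+\frac{|x_H-y_0|^2}{h^2}-1\Big).\tag{1.5}
$$

Since $G''\ge0$ and $|G'|\le1$ on $[-1,\infty)$, we have $D^2(\bar P+q)\ge\frac14I$. Thus $\bar P+q\in\mathcal S$.

**Theorem 2 (Fronts above flat ground).** *There are $y_0\in D$ and $T_0>0$, depending only on $\bar p$ and $G$, such that for each $T>T_0$ there are $\delta,h_0,L>0$ with the following property.*

*Let $0<h\le h_0$, and let $P_0\in C^1(\overline\Omega)$ be convex with*

$$
\|\nabla(P_0-\bar P-q)\|_{L^\infty}\le\delta h^3.\tag{1.6}
$$

*Then every weak solution with datum $P_0$ has a front at every time $t\in[T_0,T]$. More precisely, there is a nonempty open set $O_t$, contained in a disc of radius $Lh$ compactly contained in $D$, such that for each $x_H\in O_t$ the temperature $\partial_3P_t(x_H,\cdot)$ jumps by at least $h/2$ at some height in $(0,h)$.*

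We add four comments.

*1.* No classical solution reaches time $t_1$ in Theorem 1, or time $T_0$ in Theorem 2. The global regularity of the planar Euler equations therefore has no counterpart for (1.1) in any smooth bounded convex domain.

*2.* No symmetry is imposed on $P_0$. Both conclusions are stable under small $C^1$ perturbations of the datum that preserve convexity.

*3.* For fixed $\delta$, the Hessian of (1.5) is bounded independently of $h$, so $q\to0$ in $W^{2,r}$ for all $r<\infty$. Since $\bar p$ may be arbitrarily small, the data of Theorem 2 can be taken arbitrarily close to rest in these norms.

*4.* Our perturbations are not small in $C^2$, and we do not describe the profile at the first singular time. Global smoothness on $\mathbb T^2$, where fronts are excluded, is a separate question that we do not address.

### 1.3. Ideas of the proofs and plan of the paper

Our starting point is the work of Collot, Ghoul and Masmoudi [7] on the inviscid Prandtl system, which builds on that of Van Dommelen and Shen [17]. There, particles obey Newton's law $\ddot x=-p_x$ with a prescribed pressure. This defines an area preserving flow in the $(x,\dot x)$ plane that never becomes singular. The normal coordinate is recovered afterwards from conservation of volume. The recovery fails when the image of the wall, or of a curve of zero vorticity, overturns.

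For (1.1) the auxiliary variable is $X$, and the recovery is optimal transport. On a straight wall $\{x_2=0\}$ one even finds $\ddot X_1=-\partial_1p$, with $p=P-|x|^2/2$. Two further steps are needed.

First, the pressure is now unknown. We show that particles of small total mass follow, pointwise, a Lipschitz flow determined by the background solution alone. This combines the convexity argument behind weak–strong uniqueness [11, 15] with a boundary version of the $L^\infty$ estimates for monotone maps [4, 12]. The use of a light appendage sheared by a stable flow is familiar for the planar Euler equations [6, 10].

Second, we want a discontinuity, and not only the failure of a classical solution. The reference flow opens a gap in the support of $\rho_t$, and we find a family of segments along which $\nabla P_t$ must cross it. At a wall, the gap lies under an overturned tongue. Above flat ground nothing overturns. Instead, the cold region of the auxiliary space is stretched into a thin strip, and conservation of volume forces the cold air to spread beyond it.

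Section 2 proves the pointwise tracking of particles. Section 3 proves Theorem 1 and Corollary 1.3, and Section 4 proves Theorem 2. Appendix A turns gaps into jumps. Appendix B constructs the data with uniform potential vorticity.

### Notations

We write $\mathcal B(x,r)$ for open balls, $\partial P$ for the subdifferential, and $K_t=\operatorname{supp}\rho_t$. For $d=2$ we set $X_H=X$. Null sets of labels are discarded without comment. Every point of $K_t$ is then still a limit of particle positions $X(t,a)$.

## 2. Particles near a classical solution

Fix a classical solution $(\bar P,\bar u)$ on $[0,T]$, and $\lambda\in(0,1]$ with $\lambda I\le D^2\bar P\le\lambda^{-1}I$.

### 2.1. The reference flow

For $X\in\mathbb R^d$ define

$$
S_t(X)=\operatorname*{argmax}_{y\in\overline\Omega}\big(X\cdot y-\bar P_t(y)\big),\qquad N_t(X)=X-\nabla\bar P_t(S_t(X)).
$$

The maximiser is characterised by

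$$
N_t(X)\cdot(z-S_t(X))\le0\qquad\text{for all }z\in\overline\Omega.\tag{2.1}
$$

The map $S_t$ is $\lambda^{-1}$-Lipschitz and depends continuously on $t$. Hence $N_t$ is Lipschitz. It vanishes exactly on $\nabla\bar P_t(\overline\Omega)$, and elsewhere it is an outer normal at $S_t(X)\in\partial\Omega$.

Let $\Phi_{t,s}$ be the flow from time $s$ to time $t$ of the Lipschitz vector field

$$
V_t(X)=J(X-S_t(X)).
$$

If $\bar x(t)$ is a trajectory of $\bar u$, then $\nabla\bar P_t(\bar x(t))$ is a trajectory of $V$, by (1.1). So $\Phi_{t,s}$ maps $\nabla\bar P_s(\overline\Omega)$ onto $\nabla\bar P_t(\overline\Omega)$. As all these maps are Lipschitz, there is $C_1\ge1$ such that

$$
|N_t(Y)|\le C_1\big(|N_s(X)|+|Y-\Phi_{t,s}(X)|\big)\qquad\text{for all }X,Y,s,t.\tag{2.2}
$$

### 2.2. Stability in the mean

Let $(P_t)$ be a weak solution. Let $\bar x(t,a)$ be the trajectory of $\bar u$ starting at $x(0,a)$, and put $\bar X=\nabla\bar P_t(\bar x)$. Set

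$$
A(t)=\|X_H-\bar X_H\|_{L^2(da)},\qquad B(t)=\|x-\bar x\|_{L^2(da)}.
$$

**Lemma 2.1.** *For all $t\in[0,T]$,*

$$
A(t)^2\le A(0)^2+2\int_0^tAB\,ds,\qquad \frac\lambda2B(t)^2\le\int(X-\bar X)\cdot(x-\bar x)\,da.\tag{2.3}
$$

*If $d=2$, then $\|\nabla P_t-\nabla\bar P_t\|_{L^2}\le C\|\nabla P_0-\nabla\bar P_0\|_{L^2}$, with $C=C(\lambda,T)$.*

*Proof.* Since $J$ is skew, $\frac d{dt}|X_H-\bar X_H|^2=-2(X-\bar X)\cdot J(x-\bar x)$. This gives the first inequality. By convexity,

$$
P_t(\bar x)-P_t(x)\ge X\cdot(\bar x-x),\qquad \bar P_t(x)-\bar P_t(\bar x)\ge\bar X\cdot(x-\bar x)+\frac\lambda2|x-\bar x|^2.
$$

Both left sides have zero integral, because $x$ and $\bar x$ have the same law. Adding gives the second inequality.

For $d=2$ it follows that $B\le2A/\lambda$, and then $A(t)\le e^{2t/\lambda}A(0)$. Finally, $\|\nabla P_t-\nabla\bar P_t\|_{L^2}=\|X-\nabla\bar P_t(x)\|_{L^2(da)}\le A+B/\lambda$. $\square$

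### 2.3. Pointwise tracking

**Proposition 2.2.** *Given $M\ge1$ and $\varepsilon\in(0,1)$, there is $\eta>0$ with the following property. Let $0<h\le1$, and let a weak solution satisfy*

$$
\big|\{|\nabla P_t-\nabla\bar P_t|>\eta h\}\big|\le\eta h^d\qquad\text{for all }t\in[0,T].\tag{2.4}
$$

*(i) Let $x\in\Omega$ and $X\in\partial P_t(x)$. If $|N_t(X)|\le Mh$, then $|x-S_t(X)|<\varepsilon h$. If $\operatorname{dist}(x,\partial\Omega)\ge\varepsilon h$, then $N_t(X)=0$.*

*(ii) For almost every $a$ and all $s,t\in[0,T]$,*

$$
|N_s(X(s,a))|\le Mh\quad\Longrightarrow\quad|X(t,a)-\Phi_{t,s}(X(s,a))|\le\varepsilon h.
$$

*Proof.* **Step 1** *Recovering the physical position.* Drop the index $t$. Write $y=S(X)$, $N=N(X)$ and $e=|x-y|$. Assume one of the two hypotheses of (i), and suppose that $e\ge\varepsilon h$. Put

$$
m=\frac{x+y}2\in\Omega,\qquad r=\frac{\lambda^2\varepsilon^2h}{32M}.
$$

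For almost every $z\in\Omega\cap\mathcal B(m,r)$, monotonicity of $\partial P$ gives $(X-\nabla P(z))\cdot(x-z)\ge0$. That is,

$$
0\le N\cdot(x-z)+\big(\nabla\bar P(y)-\nabla\bar P(z)\big)\cdot(x-z)+(\nabla\bar P-\nabla P)(z)\cdot(x-z).\tag{2.5}
$$

The first term is at most $\frac12N\cdot(x-y)+|N|r$. If $|N|\le Mh$, this is at most $\lambda e^2/32$, by (2.1). If $\operatorname{dist}(x,\partial\Omega)\ge\varepsilon h$, then (2.1) gives $N\cdot(x-y)\le-\varepsilon h|N|$, and the first term is nonpositive.

The second term is at most $-\lambda e^2/4$ when $z=m$, since $x-m=m-y$. Moving $z$ by at most $r$ changes it by at most $2er/\lambda\le\lambda e^2/16$.

As $|x-z|\le e$, we conclude from (2.5) that

$$
|\nabla P-\nabla\bar P|\ge\lambda\varepsilon h/8\qquad\text{almost everywhere in }\Omega\cap\mathcal B(m,r).
$$

By convexity of $\Omega$, this set has measure at least $c_\Omega r^d$. This contradicts (2.4) for small $\eta$, so $e<\varepsilon h$. Under the second hypothesis $y$ is therefore an interior point, and $N=0$.

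**Step 2** *Following a particle.* Let $L_0$ be the Lipschitz constant of $V$. Decrease $\eta$ so that (i) holds with $M'=C_1(M+1)$ and $\varepsilon'=\varepsilon e^{-L_0T}/(2+2T)$. By Fubini's theorem, for almost every $a$,

$$
|\dot X-V_t(X)|\le|x-S_t(X)|\le\varepsilon'h
$$

at almost every time at which $|N_t(X)|\le M'h$. By (2.2), this last condition holds as long as $|X(t,a)-\Phi_{t,s}(X(s,a))|\le\varepsilon h$. Gronwall's lemma then bounds the deviation by $\varepsilon'hTe^{L_0T}\le\varepsilon h/2$. A continuity argument, forward and backward from time $s$, proves (ii). $\square$

## 3. Fronts at a wall

### 3.1. Proof of Theorem 1

**Step 1** *The reference flow near the wall.* Let $\gamma(s)$ parametrise $\partial\Omega$ by arclength, so that $\gamma'=\tau=Jn$ and $n'=\kappa\tau$. By (2.1), the points outside $\nabla\bar P_t(\overline\Omega)$ are exactly those of the form

$$
X=\nabla\bar P_t(\gamma(s))+\zeta n(s),\qquad\zeta>0,
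$$

and then $\gamma(s)=S_t(X)$ and $\zeta=|N_t(X)|$. Write $\bar P_{\tau\tau}=\tau\cdot D^2\bar P\tau$ and $\bar P_{\tau n}=n\cdot D^2\bar P\tau$. The Jacobian of this parametrisation has modulus $\bar P_{\tau\tau}+\kappa\zeta>0$, so $(s,\zeta)$ are $C^1$ coordinates.

Let $U(t,s)=\bar u\cdot\tau$. On the wall, (1.1) reads $\partial_t\nabla\bar P+UD^2\bar P\,\tau=J(\nabla\bar P-\gamma)$. The equation $\dot X=V_t(X)$ thus becomes

$$
(\dot s-U)D^2\bar P\,\tau+\dot\zeta\,n+\kappa\zeta\dot s\,\tau=\zeta\tau,
$$

that is,

$$
\dot s=U+\frac{\zeta(1-\kappa U)}{\bar P_{\tau\tau}+\kappa\zeta},\qquad\dot\zeta=-(\dot s-U)\bar P_{\tau n}.\tag{3.1}
$$

Let $\gamma(\sigma(t))$ be the trajectory of $\bar u$ starting at $x_0$, and put $\xi=s-\sigma(t)$. Since $\Phi$ is Lipschitz, a trajectory with $|\xi|+\zeta=O(h)$ at one time has this property at all times. For such trajectories, as $h\to0$,

$$
\dot\xi=(\partial_sU)\xi+b\zeta+o(h),\qquad\dot\zeta=-b\bar P_{\tau n}\zeta+o(h),\qquad b=\frac{1-\kappa U}{\bar P_{\tau\tau}},
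$$

with coefficients evaluated at $(t,\sigma(t))$. Hence

$$
\xi(t)=k_1(t)\xi_0+k_2(t)\zeta_0+o(h),\qquad\zeta(t)=k_3(t)\zeta_0+o(h),\tag{3.2}
$$

where $k_1,k_3>0$, $k_2(0)=0$ and $\dot k_2(0)=b(0)\neq0$. Choose $t_*$ so that $k_2\ne0$ on $(0,t_*]$. For the state of rest, $k_2(t)=t$. On $[t_1,t_*]$, both $|k_2|$ and $k_3$ are bounded away from zero.

**Step 2** *Choice of parameters.* Fix $M=2+2\max k_3+2\operatorname{Lip}(N_0)$, and let $\varepsilon$ be small. By Lemma 2.1, (1.3) and Chebyshev's inequality, the set in (2.4) has measure at most $C\delta^2h^2/\eta^2$. We choose $\delta\le\varepsilon$ so that Proposition 2.2 applies.

Below, $f\approx g$ means $|f-g|\le(C\varepsilon+o(1))h$ as $h\to0$, uniformly for $t\in[t_1,t_*]$. The constant $C$ is independent of $\varepsilon$. We take $\varepsilon$ small first, and then $h_0$ small.

**Step 3** *The tongue overturns.* Consider a particle with $\zeta_0=|N_0(X(0,a))|\le Mh$. Proposition 2.2(i) gives $S_0(X(0,a))\approx x(0,a)$, and therefore

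$$
\zeta_0\approx|\nabla q(x(0,a))|.
$$

If $\zeta_0\ge h/3$, then (1.3) places $x(0,a)$ in $\mathcal B(x_0,\delta h)$. Thus

$$
h/3\le\zeta_0\le Mh\quad\Longrightarrow\quad\xi_0\approx0.\tag{3.3}
$$

By (1.3) and continuity, the open set $\{\,||\nabla q|-h|<\varepsilon h\}\subset\Omega$ is nonempty. Particles starting there have $\zeta_0\le2h\operatorname{Lip}(N_0)\le Mh$, and hence $(\xi_0,\zeta_0)\approx(0,h)$.

Fix $t\in[t_1,t_*]$. By Proposition 2.2(ii) and (3.2), one of these particles provides a point $x^*\in\Omega$ at which $P_t$ is differentiable, and such that $X^*=\nabla P_t(x^*)$ has coordinates

$$
(\xi^*,\zeta^*)\approx(k_2h,k_3h).\tag{3.4}
$$

We claim that **no point $X\in K_t$ satisfies both**

$$
|S_t(X)-S_t(X^*)|\le7\varepsilon h\qquad\text{and}\qquad\tfrac25k_3h\le|N_t(X)|\le\tfrac35k_3h.\tag{3.5}
$$

Such a point would have $\xi\approx k_2h$. Take a particle with $X(t,a)\approx X$, and follow it back to time $0$ using Proposition 2.2(ii) and (3.2). Its initial coordinates satisfy $\zeta_0\approx\zeta/k_3\in[2h/5,3h/5]$ and $\xi\approx k_1\xi_0+k_2\zeta_0$. By (3.3), $\xi_0\approx0$. Hence $k_2h\approx k_2\zeta/k_3$. This is impossible, since these two numbers differ by at least $2|k_2|h/5$.

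**Step 4** *The front.* Let $n^*$ be the outer normal at $S_t(X^*)$. Proposition 2.2(i) gives $|x^*-S_t(X^*)|<\varepsilon h$. For $x\in\Omega\cap\mathcal B(x^*,\varepsilon h)$ close enough to $x^*$, consider the segment

$$
I_x=[x,\ x-4\varepsilon h\,n^*].
$$

At the first endpoint, every subgradient satisfies $|N_t|>\frac35k_3h$, by (3.4) and upper semicontinuity of $\partial P_t$.

The second endpoint is within $2\varepsilon h$ of $S_t(X^*)-4\varepsilon hn^*$. For small $h$ it therefore lies in $\Omega$, at distance at least $2\varepsilon h$ from the boundary. So $I_x\subset\Omega$, and every subgradient at this endpoint satisfies $N_t=0$.

All of $I_x$ is within $6\varepsilon h$ of $S_t(X^*)$. By Proposition 2.2(i) and Step 3, no subgradient along $I_x$ that belongs to $K_t$ has $|N_t|\in[\frac25k_3h,\frac35k_3h]$.

Lemma A.1 with $f=|N_t|$ now yields a point of $I_x$ carrying two subgradients whose values of $|N_t|$ differ by at least $k_3h/5$. Since $N_t$ is Lipschitz, they are at distance at least $ch$. The set $\{\operatorname{diam}\partial P_t\ge ch\}$ thus meets every $I_x$. Its projection along $n^*$ contains an interval, so it has positive $\mathcal H^1$ measure. $\square$

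### 3.2. Proof of Corollary 1.3

Part (ii) follows from Theorem 1 for the state of rest and Lemma B.1. For (i) we use the local existence theorem of Silini [16], in the following form: in a smooth bounded convex planar domain, every element of $\mathcal S$ is the datum of a classical solution on some time interval.

**Step 1** *The condition at $x_0$.* Fix $\bar P_0\in\mathcal S$ and a point $x_0$ with $\kappa(x_0)>0$. For $\mu>0$, write the initial velocity associated with $\mu\bar P_0$ as $J\nabla\chi_\mu$, where $\chi_\mu=0$ on $\partial\Omega$. The curl of (1.1) gives

$$
\operatorname{div}\big(J^TD^2\bar P_0\,J\nabla\chi_\mu\big)=\Delta\bar P_0-2/\mu.
$$

By Hopf's lemma applied to $\chi_\mu-\chi_{\mu'}$, the tangential velocity $\partial_n\chi_\mu(x_0)$ is an injective function of $\mu$. The hypothesis of Theorem 1 therefore fails for at most one $\mu$. After an arbitrarily small change of $\bar P_0$, we may assume that it holds. We apply the theorem with $t_1<\min(T,t_*)$.

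**Step 2** *The perturbation.* Choose orthonormal coordinates with $x_0=0$ and $\Omega\subset\{x_2>0\}$. For $0<\varrho<\delta/2$, set

$$
q=2\varrho h^2\,G\Big(\frac{x_2}{\varrho h}+\frac{4x_1^2}{\delta^2h^2}-1\Big).
$$

In $\overline\Omega$, this function is supported in $\{|x_1|\le\delta h/2,\ x_2\le\varrho h\}\subset\mathcal B(0,\delta h)$. Moreover,

$$
|\nabla q(0)|=2h,\qquad\|\nabla q\|_{L^2}^2\le20\delta\varrho h^4,\qquad D^2q\ge-16\varrho\delta^{-2}I.
$$

For $\varrho$ small, independently of $h$, we get $\bar P_0+q\in\mathcal S$ and (1.3). The Hessian of $q$ is bounded independently of $h$, so $q\to0$ in $W^{2,r}$ as $h\to0$. Finally, (1.3) is an open condition in $C^1$. The union of all the open sets so obtained proves (i). $\square$

## 4. Fronts above flat ground

### 4.1. The vortex

Put $\Pi(y)=|y|^2/2+\bar p(y)$ for $y\in\mathbb R^2$. Then $\nabla\Pi(y)=k(|y|)y$ for a positive function $k$. This map is a diffeomorphism of $\mathbb R^2$, equal to the identity outside a closed disc contained in $D$. It is $\frac32$-Lipschitz, and its inverse is $2$-Lipschitz. The horizontal flow of the steady solution (1.4) is the area preserving map

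$$
\psi_t(y)=e^{t\alpha(|y|)J}y,\qquad\alpha=1-1/k.
$$

In the notation of Section 2, $\lambda=1/2$, and $N(X)$ is $X$ minus its Euclidean projection onto $\overline\Omega$. The reference flow preserves $X_3$ and $\operatorname{dist}(X_H,D)$, and

$$
\Phi_{t,0}\big(\nabla\Pi(y),X_3\big)=\big(\nabla\Pi(\psi_t(y)),X_3\big)\qquad\text{for }y\in\overline D,\ X_3\in\mathbb R.\tag{4.1}
$$

The function $\alpha$ vanishes for large radii but not identically. Choose $r_0>0$ with $\beta=|r_0\alpha'(r_0)|>0$, and set $y_0=(r_0,0)\in D$. Define

$$
E_t=\psi_t\big(\overline{\mathcal B}(y_0,5h)\big),\qquad\text{so that}\quad|E_t|=25\pi h^2.
$$

Up to a rotation, $D\psi_t(y_0)$ is a shear of slope $\pm\beta t$. Its smaller singular value is thus at most $1/(\beta t)$. By Taylor's formula, for $0<t\le T$ and $h$ small depending on $T$, there is a unit vector $\nu=\nu(t)$ with

$$
E_t\subset\Big\{y:\ |\nu\cdot(y-\psi_t(y_0))|\le\frac{6h}{\beta t}\Big\}.\tag{4.2}
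$$

### 4.2. Proof of Theorem 2

Given $T$, we choose $L$ large and $\varepsilon$ small, then $\delta\le\varepsilon$ small, and finally $h_0$ small. The constants $C_T$ depend on none of these four parameters. The time $T_0$ is determined in Step 3.

Let $Q$ be the support of $q$ in $\overline\Omega$. From (1.5),

$$
Q\subset\overline{\mathcal B}(y_0,h)\times[0,\delta h],\qquad|\nabla_Hq|\le\frac h4,\qquad-\frac h{8\delta}\le\partial_3q\le0.\tag{4.3}
$$

**Step 1** *The cold anomaly is light.* The quantities $X_3$, $\bar X_3$ and $\bar x_3$ are constant in time, and $X_3-\bar X_3=\partial_3q(x(0,a))+O(\delta h^3)$. Since $\partial_3q\le0$ and $x_3(t,a)\ge0$,

$$
\int(X_3-\bar X_3)(x_3-\bar x_3)\,da\le\int_\Omega x_3|\partial_3q|\,dx+C\delta h^3B\le\delta h^5+C\delta h^3B.
$$

The sign of $\partial_3q$ is essential here, because its $L^2$ norm is too large for our purposes.

The second inequality in (2.3) now gives $B^2\le C(A^2+\delta h^5)$. By (1.6) and (4.3), $A(0)^2\le C\delta h^5$. Gronwall's lemma yields

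$$
A(t)^2+B(t)^2\le C_T\delta h^5\qquad\text{on }[0,T].\tag{4.4}
$$

Write $\nabla P_t(x)-\nabla\bar P(x)=(X-\bar X)+(\nabla\bar P(\bar x)-\nabla\bar P(x))$. On the labels starting outside $Q$, the squared $L^2$ norm of this quantity is at most $C_T\delta h^5$. The remaining labels have mass at most $\pi\delta h^3$. The set in (2.4) thus has measure at most $(C_T\eta^{-2}+\pi)\delta h^3$. For small $\delta$, Proposition 2.2 applies with $M=4$.

**Step 2** *Location of the mildly cold air.* We claim that for $x\in\Omega$ and $X\in\partial P_t(x)\cap K_t$,

$$
X_3\ge-h\quad\Longrightarrow\quad|X_H-\nabla\Pi(x_H)|\le4\varepsilon h,\tag{4.5}
$$

$$
-h\le X_3\le-h/2\quad\Longrightarrow\quad x_H\in E_t.\tag{4.6}
$$

Suppose $X_3\ge-h$. Then $X$ is a limit of positions of particles whose conserved temperature lies in $(-2h,1+\delta h^3]$. Initially their horizontal component is within $\delta h^3$ of $\overline D$. So $|N(X(0,a))|\le3h$, and they follow the reference flow up to an error $\varepsilon h$. Hence $|N(X)|\le4h$ and $|N(X)_H|\le2\varepsilon h$. Proposition 2.2(i) gives $|x-S(X)|<\varepsilon h$. Since $X_H=\nabla\Pi(S(X)_H)+N(X)_H$, this proves (4.5).

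If also $X_3\le-h/2$, these particles start in $Q$, because the initial temperature outside $Q$ is at least $-\delta h^3$. Therefore $|X_H(0,a)-\nabla\Pi(y_0)|\le2h$, and $X_H(0,a)=\nabla\Pi(y)$ with $|y-y_0|\le4h$. Passing to the limit and using (4.1) and (4.5), we find such a $y$ with

$$
|\nabla\Pi(x_H)-\nabla\Pi(\psi_t(y))|\le5\varepsilon h.
$$

Thus $|\psi_t^{-1}(x_H)-y|\le C_T\varepsilon h\le h$, which proves (4.6).

**Step 3** *The cold air leaves the strip.* Let $D_t=\mathcal B(\psi_t(y_0),Lh)$. For small $h$, this disc lies in $D$ at distance at least $h$ from $\partial D$. We claim that for $t\in[T_0,T]$ there is a point $x^*$ of differentiability of $P_t$ with

$$
x_H^*\in D_t\setminus E_t,\qquad\partial_3P_t(x^*)<-h.\tag{4.7}
$$

Suppose there is none. Call *cold* the particles starting in

$$
\Big\{x\in\Omega:\ \frac{x_3}{\delta h}+\frac{|x_H-y_0|^2}{h^2}\le\frac12\Big\}.
$$

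Their mass is $\pi\delta h^3/8$. Put $g=|G'(-1/2)|$ and $\theta=gh/(16\delta)$. For small $\delta$, their temperature is at most $-\theta$, and $\theta\ge2h$.

The horizontal reference positions $\bar x_H(t,a)$ of the cold particles are within $C_Th$ of $\psi_t(y_0)$. By (4.4) and Chebyshev's inequality, for $L$ large at least half of the cold mass lies above $D_t$. By our supposition, it then lies above $E_t$.

Let $x$ be the position of such a particle, and $X=\nabla P_t(x)$. Set

$$
w=\frac{13h}{\beta t},\qquad x^\pm=\big(x_H\pm w\nu,\ x_3/2\big).
$$

By (4.2), and for $L$ large, both points $x_H^\pm$ lie in the open set $D_t\setminus E_t$. Above this set, every gradient has third component at least $-h$. Taking limits of gradients, we obtain $X^\pm\in\partial P_t(x^\pm)\cap K_t$ with $X_3^\pm\ge-h$. Monotonicity and (4.5) give

$$
\begin{aligned}
0&\le\sum_\pm(X-X^\pm)\cdot(x-x^\pm)\\
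&=w\,\nu\cdot(X_H^+-X_H^-)+\frac{x_3}2\big(2X_3-X_3^+-X_3^-\big)\\
&\le w(3w+8\varepsilon h)-x_3(\theta-h).
\end{aligned}
$$

For $\varepsilon$ small we have $8\varepsilon h\le w$, and so $x_3\le8w^2/\theta$. Half of the cold mass is therefore contained in $E_t\times(0,8w^2/\theta]$. Conservation of volume requires

$$
\frac{\pi\delta h^3}{16}\le25\pi h^2\cdot\frac{8w^2}\theta=\frac{C_0\,\delta h^3}{g\beta^2t^2},
$$

where $C_0$ is an absolute constant. This fails for $t\ge T_0$, with $T_0$ depending only on $g$ and $\beta$. The claim follows.

**Step 4** *The front.* Let $x^*$ be as in (4.7). Take a small disc $O_t\subset D_t\setminus E_t$ around $x_H^*$, so that for $y\in O_t$ every subgradient at $(y,x_3^*)$ has $X_3<-h$.

At the point $(y,h)$, Proposition 2.2(i) shows that every subgradient has $N(X)=0$, and hence $X_3\ge0$. In particular $x_3^*<h$, by monotonicity. By (4.6), no subgradient belonging to $K_t$ on the vertical segment between these two points has $X_3\in[-h,-h/2]$.

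Lemma A.1 with $f(X)=X_3$ gives a point of this segment, necessarily below height $h$, at which the left vertical derivative of $P_t$ is less than $-h$ and the right one is greater than $-h/2$. The set of these points projects onto $O_t$, so it has positive $\mathcal H^2$ measure. $\square$

## Appendix A. From gaps to jumps

**Lemma A.1.** *Let $P$ be convex and Lipschitz on $\Omega$, and let $K=\operatorname{supp}(\nabla P)_\#dx$. Let $f:\mathbb R^d\to\mathbb R$ be continuous, $c_1<c_2$, and let $I\subset\Omega$ be a compact segment. Assume that:*

* *$f<c_1$ on the subdifferential at one endpoint of $I$, and $f>c_2$ on the subdifferential at the other;*
* *$f(X)\notin[c_1,c_2]$ whenever $x\in I$ and $X\in\partial P(x)\cap K$.*

*Then there are $x\in I$ and $X,X'\in\partial P(x)$ with $f(X)<c_1$ and $f(X')>c_2$.*

*Proof.* The graph of $\partial P$ is closed and bounded in $\Omega\times\mathbb R^d$, and $\nabla P\in K$ almost everywhere. Taking limits of gradients shows that $\partial P(x)\cap K\ne\emptyset$ for every $x\in\Omega$.

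Let $I_1$ be the set of $x\in I$ for which $\partial P(x)\cap K$ meets $\{f\le c_1\}$. Define $I_2$ in the same way with $\{f\ge c_2\}$. These sets are closed and nonempty, and they cover $I$. Since $I$ is connected, they intersect. The inequalities are strict by the second hypothesis. $\square$

## Appendix B. Data with uniform potential vorticity

The construction uses the classical correspondence between planar solutions of $\det D^2P=1$ and holomorphic functions.

**Lemma B.1.** *Let $\Omega\subset\mathbb R^2$ be bounded and convex, $x_0\in\partial\Omega$, and $\delta,h>0$. There is $q\in C^\infty(\overline\Omega)$ satisfying (1.3), with $|\nabla q|\le3h$, $I+D^2q>0$ and $\det(I+D^2q)=1$.*

*Proof.* Choose coordinates with $x_0=0$ and $\Omega\subset\{x_2>0\}$. For small $m>0$, put $\ell=2me^{-2h/m}$. On the closed upper half-plane define

$$
F(z)=z+im\big(\log(z+i\ell)-\log(z+2im)\big).
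$$

Write $F'=f_1+if_2$. Since $\operatorname{Re}\frac{im}{z+i\ell}>0$ and $\big|\frac{m}{z+2im}\big|\le\frac12$, we have $f_1\ge1/2$. Define $x$ and $X$ by

$$
z=X_1+ix_2,\qquad F(z)=x_1+iX_2.
$$

The map $z\mapsto x$ is a diffeomorphism of the closed half-plane. The Cauchy–Riemann equations give

$$
\frac{\partial X}{\partial x}=\frac1{f_1}\begin{pmatrix}1&f_2\\ f_2&f_1^2+f_2^2\end{pmatrix}.
$$

This matrix is symmetric and positive, with determinant $1$. So $X=x+\nabla q$ for a smooth function $q$ with the required Hessian, and $|\nabla q|=|F(z)-z|$.

The point $z=0$ corresponds to $x=0$, where $|\nabla q|=2h$. Everywhere, $|x_1-X_1|\le\pi m$ and

$$
1\le\Big|\frac{z+2im}{z+i\ell}\Big|\le\min\Big(\frac{2m}\ell,\ 1+\frac{2m}{|z|}\Big).
$$

Hence $|\nabla q|\le2h+\pi m$. If $|x|\ge5m$, then $|z|\ge m$, and so $|\nabla q|\le m(\pi+\log3)\le5m$. As $m\to0$ with $h$ fixed, $\nabla q$ therefore tends to zero in $L^2(\Omega)$ and uniformly outside $\mathcal B(0,\delta h)$. All the conditions hold for small $m$. $\square$
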